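\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Mb}{\mathbb{M}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\res}{{\upharpoonright}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Interval patterns, grids, and Kim's lemma in NSOP$_n$ theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a theory which is NSOP$_n$ for some $n$ is NSOP$_1$ exactly when it satisfies the following weak form of Kim's lemma:
\begin{itemize}
\item[$(\star)$] If $M$ is a model and $\varphi(x,b)$ divides along some $M$-invariant extension of $\tp(b/M)$, then it divides along every strongly $M$-bi-invariant extension.
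\end{itemize}
The same is true of generic stationary local character. Both results come from a dichotomy: every SOP$_1$ theory either has SOP$_n$ for all $n$, or has a definable family of sets indexed by intervals in which consistency corresponds to disjointness of the intervals.

We also show that every NSOP$_4$ theory with an infinite $k$-grid realizes all finite graphs as consistency-inconsistency patterns, that is, has PM$^{(2)}$. In arbitrary theories, we show that a $k$-grid yields a $2$-grid and that it refutes generic stationary local character in $\mathsf{ZFC}$. This answers two questions of Hanson.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Weaves}, Hanson arranges several forms of Kim's lemma and several forbidden configurations into a diagram that runs from the class NBTP of Kruckman and Ramsey \cite{NKL} to the class NPM$^{(2)}$ of Bailetti \cite{Bai24}. Every class in the diagram contains the NSOP$_1$ theories. Shelah's classes NSOP$_n$ \cite{Sh500} enlarge NSOP$_1$ in a different way, and this paper is about how the two hierarchies meet.

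\begin{defn}
Let $T$ be a complete theory.
\begin{itemize}
\item For $n\geq 3$, $T$ has \emph{SOP$_n$} if some definable relation $R$ has an infinite chain (a sequence with $R(b_i,b_j)$ for $i<j$), while $R(x_0,x_1)\wedge\dots\wedge R(x_{n-1},x_0)$ is inconsistent.
\item An \emph{infinite $k$-grid} is a family $(\varphi(x,b_{i,j}):i,j\in\Qb)$ that is consistent on chains and $k$-inconsistent on antichains. Here a chain is strictly increasing in both coordinates,\footnote{Allowing all chains of the product order gives the same property of theories: reindex by $(i,j)\mapsto((i,j),(j,i))$, with pairs ordered lexicographically.} and an antichain is strictly increasing in one and strictly decreasing in the other.
\item $T$ has \emph{PM$^{(2)}$} if there is a formula $\varphi(x,y)$ such that for every finite graph there are parameters $b_v$, one for each vertex, for which $\{\varphi(x,b_v):v\in A\}$ is consistent exactly when $A$ contains no edge \cite[Prop.~6.3]{Bai24}.
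\end{itemize}
Let $M$ be a model and $q$ a global $M$-invariant type.
\begin{itemize}
\item $q$ is \emph{bi-invariant} if $b\models q\res Mc$ implies that $\tp(c/Mb)$ has a global $M$-invariant extension. It is an \emph{heir-coheir} if $q$ and all these types $\tp(c/Mb)$ are finitely satisfiable in $M$.
\item $q$ is \emph{strongly bi-invariant}, or a \emph{strong heir-coheir}, if $q^{\otimes\omega}$ has the corresponding property.
\item $\varphi(x,y)$ \emph{($k$-)divides along} $q$ if its instances on a Morley sequence in $q$ are ($k$-)inconsistent.
\end{itemize}
\end{defn}

By theorems of Mutchnik \cite{Mut} and Chernikov \cite{Che26}, SOP$_1$, SOP$_2$, and SOP$_3$ are equivalent for theories. So the question is which configurations must appear in an NSOP$_n$ theory with SOP$_3$. Chernikov asked whether the SOP$_n$ hierarchy collapses within NTP$_2$ \cite[Prob.~3.16]{Che14}. Bailetti \cite{Bai26} asked, much more strongly, whether every SOP$_3$ theory without the strict order property has PM$^{(2)}$. The closest earlier results are these.
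\begin{itemize}
\item Bailetti's question has a positive answer for free amalgamation theories satisfying a normality condition \cite{Bai26}.
\item An unproved hypothesis on directed graphs implies the collapse within NTP$_2$ \cite{Mut26}, and also a positive answer to Bailetti's question for NSOP$_n$ theories \cite{Bai26}.
\item An infinite $k$-grid refutes $(\star)$ and, under $\mathsf{GCH}$, generic stationary local character \cite[Sec.~5]{Weaves}. The failure of either property implies the antichain tree property ATP \cite[Props.~1.7, 3.10]{NCTP}.
\end{itemize}

We work with a configuration that lies between ATP and grids, which we call an \emph{interval pattern} (Definition~\ref{defn:interval}), and prove the following.
\begin{itemize}
\item Every NSOP$_n$ theory with SOP$_3$ has an interval pattern (Theorem~\ref{thm:dichotomy}).
\item Among NSOP$_n$ theories, NSOP$_1$ is equivalent to $(\star)$ and to generic stationary local character (Theorem~\ref{thm:main}). Every condition between NSOP$_1$ and one of these is therefore equivalent to NSOP$_1$ as well.
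\item An NSOP$_4$ theory has an infinite $k$-grid for some $k$ if and only if it has PM$^{(2)}$ (Theorem~\ref{thm:grid}).
\end{itemize}
The last result settles the NSOP$_4$ case of Hanson's question whether a $2$-grid gives the random graph pattern. Propositions~\ref{prop:grids} and~\ref{prop:failure} answer two more questions from \cite[Sec.~5]{Weaves} for all theories. We do not settle Bailetti's question, even for NSOP$_4$ theories. The missing step is Question~\ref{quest:gap}.

We use NSOP$_n$ to bend an indiscernible sequence into a cycle. A property that is lost at one step of the cycle must be regained at another, so two adjacent blocks can exchange their behavior. This is in the spirit of Shelah's proof that an unstable theory has the independence property or the strict order property \cite[Thm.~II.4.7]{Sh}. Iterating the exchange produces sets that alternately meet and miss the intervals of an SOP$_3$ sequence. If such sets have too few common points, they form an interval pattern themselves. Otherwise their common points give an interval pattern in the opposite variable.

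\section{Interval patterns}\label{sec:patterns}

We work in a monster model $\Mb$ of $T$ and identify formulas with the sets they define. A family of definable sets is \emph{uniform} if its members are instances of one formula. A finite family is \emph{consistent} if its intersection is non-empty. Products of linear orders are ordered lexicographically, and countable linear orders are embedded in $\Qb$ without comment.

Many of our parameters are indexed by pairs $(e,s)$, where $e$ is a label and $s$ is an increasing tuple of rationals whose length depends on $e$. The entries of $s$ are the \emph{coordinates} of $(e,s)$. Such a family is \emph{indiscernible} if every automorphism of $(\Qb,<)$ induces an elementary map on it. By Ramsey's theorem and compactness, any satisfiable set of first-order requirements that is invariant under $\Aut(\Qb,<)$ is satisfied by an indiscernible family.

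\begin{defn}\label{defn:interval}
An \emph{interval pattern} consists of uniform families $(P_t:t\in\Qb)$ and $(H_{i,j}:i<j\in\Qb)$, in the same variables, such that
\begin{itemize}
\item $P_t\cap H_{i,j}=\varnothing$ whenever $i<t<j$, and
\item finitely many sets $H_{i,j}$ and $P_t$ are consistent whenever the intervals $[i,j]$ are pairwise disjoint and contain none of the points $t$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:one-formula}
If $T$ has an interval pattern, then there is a family $(\varphi(x,b_{i,j}):i<j\in\Qb)$ with the following property. For finitely many intervals with pairwise distinct endpoints, the corresponding instances are consistent if and only if the intervals are pairwise disjoint.
\end{lem}
\begin{proof}
Index the pattern by $\Qb\times 3$ and take $P_{(i,0)}\cap H_{(i,1),(j,1)}\cap P_{(j,2)}$. If two of the intervals meet, then the left endpoint of one lies strictly inside the other.
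\end{proof}

Representing a binary tree by nested intervals shows that this formula has ATP: antichains are consistent and comparable pairs are not.

\begin{defn}
Suppose that for each label $e$ we have a uniform family $(X_{e,s})_s$. A \emph{configuration} is a finite set of pairs $(e,s)$, no two of which share a coordinate. It is \emph{separated} if its members can be listed so that all coordinates of each member precede all coordinates of the next. The family $(X_{e,s})_{e,s}$ is \emph{homogeneous} if the consistency of a configuration depends only on its labels and the order type of its coordinates.
\end{defn}

A \emph{$k$-nest} is a set of intervals $[i_1,j_1],\dots,[i_k,j_k]$ with $i_1<\dots<i_k<j_k<\dots<j_1$. The next proof follows the usual method for passing from $k$-inconsistency to $2$-inconsistency (compare \cite[Lem.~3.20]{AKL}).

\begin{lem}\label{lem:nests}
Let $(X_{i,j}:i<j\in\Qb)$ be a uniform homogeneous family in which separated configurations are consistent. If some nest is inconsistent, then $T$ has an interval pattern.
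\end{lem}
\begin{proof}
Let $k$ be least such that, for some $r$, a union of $r$ many $k$-nests lying in disjoint intervals is inconsistent. Then $k\geq 2$, and any union of smaller nests lying in disjoint intervals is consistent. Use $r\times\Qb\times k$ as the index order and put
\[
H_{i,j}=\bigcap_{l<r}\ \bigcap_{0<h<k}X_{(l,i,h),(l,j,k-h)},\qquad
P_t=\bigcap_{l<r}X_{(l,t,0),(l,t,1)}.
\]
If $i<t<j$, then $P_t\cap H_{i,j}$ involves $r$ many $k$-nests in disjoint intervals, so it is empty by homogeneity. Disjoint intervals and points outside them give only nests of sizes $k-1$ and $1$, lying in disjoint intervals.
\end{proof}

\begin{prop}\label{prop:interleave}
Suppose that $T$ has no interval pattern. If all separated configurations of a homogeneous family are consistent, then all of its configurations are consistent.
\end{prop}
\begin{proof}
A \emph{layout} of a configuration $\Gamma$ is a partition of its coordinates into convex classes $K_1<\dots<K_p$, together with signs $\epsilon_1,\dots,\epsilon_p\in\{1,-1\}$. The \emph{$N$th power} of the layout consists of $N$ copies of $\Gamma$, where a coordinate $u\in K_c$ of the $i$th copy is placed at $(c,\epsilon_c i,u)$. The layout is \emph{good} if all its powers are consistent. We call $\Gamma$ \emph{good} if its one-class layout is good, which means that any number of consecutive copies of $\Gamma$ are jointly consistent.

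\medskip
\noindent\emph{Claim.} If $\Gamma$ is good, then every convex partition of its coordinates has a good choice of signs.

\smallskip
It is enough to split one class $K_c$ of a good layout into two parts $K'<K''$. Negating all signs only renumbers the copies, so assume $\epsilon_c=1$. For $i<j$, form a copy of $\Gamma$ by placing each $u\in K''$ at $(c,j,u)$ and each other coordinate $u\in K_d$ at $(d,\epsilon_d i,u)$. Let $X_{i,j}$ be the intersection of the sets in this copy. This is a uniform homogeneous family.

Pairwise disjoint intervals give powers of the original layout, so they are consistent. By Lemma~\ref{lem:nests}, nests are consistent too. But nests give the powers of the layout in which $K'$ has sign $1$, $K''$ has sign $-1$, and the other classes are unchanged. This proves the claim.

\medskip
Separated configurations are good. Every configuration is obtained from a separated one by repeatedly transposing adjacent coordinates of different members. So suppose that $\Gamma$ is good, that $u<v$ are such coordinates, and that $\Gamma'$ is the result of transposing them. We show that $\Gamma'$ is good.

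Let $\Delta$ consist of $N$ consecutive copies of $\Gamma$. It is good. Write $u_l,v_l$ for the copies of $u,v$, and $a_l$ for the member containing $u_l$. Partition the coordinates of $\Delta$ into the pairs $\{u_l,v_l\}$ and singletons. Choose good signs, and let $\delta_l$ be the sign of $\{u_l,v_l\}$. From the third power, select each $a_l$ from copy number $2+\delta_l$ and every other member of $\Delta$ from copy number $2$. In the selected configuration $v_l$ precedes $u_l$, and all other comparisons are as in $\Delta$. Hence $N$ consecutive copies of $\Gamma'$ are consistent.
\end{proof}

\begin{prop}\label{prop:grids}
If $T$ has an infinite $k$-grid, then it has an interval pattern and an infinite $2$-grid.
\end{prop}
\begin{proof}
Keep the members $X_{i,j}$ of the grid with $i<j$. We may assume that their parameters are indiscernible. Pairwise disjoint intervals form a chain and nests are antichains, so Lemma~\ref{lem:nests} gives an interval pattern.

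Now restrict to $i<0<j$ and reindex both half-lines by $\Qb$. Consistency then depends only on the order types of the two coordinates. Call a sequence of antichains a \emph{stack} if each lies strictly below the next in both coordinates. Let $k'$ be least such that some stack of antichains of size $k'$ is inconsistent, and let $r$ be the length of such a stack. Then $2\leq k'\leq k$. Put
\[
G_{i,j}=\bigcap_{l<r}\ \bigcap_{0<h<k'}X_{(l,i,h),(l,j,-h)}.
\]
A chain of indices gives a stack of antichains of size $k'-1$, which is consistent. A two-element antichain gives a stack of $r$ antichains of size $2k'-2\geq k'$, which is not.
\end{proof}

\section{Interval patterns from SOP$_3$}\label{sec:dichotomy}

\begin{lem}\label{lem:cycle}
Suppose that $T$ is NSOP$_n$ and that $(e_i:i<\omega)$ is a $B$-indiscernible sequence of possibly infinite tuples. Then there are $d_0,\dots,d_n$ with $d_0=d_n=e_0$, $d_1=e_1$, and $d_ld_{l+1}\equiv_B e_0e_1$ for all $l<n$.
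\end{lem}
\begin{proof}
Append an enumeration of $B$ to each $e_i$. Every formula in $\tp(e_0B,e_1B)$ has an infinite chain and therefore an $n$-cycle. By compactness the whole type has an $n$-cycle. The $B$-parts of its terms coincide, and an automorphism moves its first two terms to $e_0B$ and $e_1B$.
\end{proof}

For the rest of this section, $T$ is NSOP$_n$ and $R$ witnesses SOP$_3$. Write $C(z)=\{x:R(x,z)\}$.

\begin{defn}
Let $(b_t)$ be an $R$-chain. The \emph{$r$-cell} with coordinates $s_1<\dots<s_r<t_1<\dots<t_r$, where $r\geq1$, is
\[
\{x: R(b_{s_i},x)\text{ and }R(x,b_{t_i})\text{ for all }i\leq r\}.
\]
Its \emph{gap} is $(s_r,t_1)$ and its \emph{hull} is $[s_1,t_r]$. A cell is \emph{on} a set $I$ if its coordinates lie in $I$.
\end{defn}

Cells are a variant of the description of SOP$_3$ by intervals in \cite{KRS}. If all coordinates of a cell $D$ are greater than $u$, then $C(b_u)\cap D=\varnothing$, since $R$ has no $3$-cycle. If they are all less than $u$ and the chain is indexed by $\Qb$, then $C(b_u)\cap D$ contains a cell.

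\begin{lem}\label{lem:alternate}
Let $(b_t:t\in\Qb)$ be a $B$-indiscernible $R$-chain. Let $\Theta$ be a countable non-empty family of $B$-definable sets, each of which meets every cell. Then there are $\theta_*\in\Theta$ and $r\geq 1$ such that, for all convex sets $I_0<J_0<I_1<\dots<J_{m-1}<I_m$, some $z$ satisfies the following:
\begin{enumerate}
\item[(a)] $C(z)\cap\theta\cap D\neq\varnothing$ whenever $\theta\in\Theta$ and $D$ is a cell on some $I_l$.
\item[(b)] $C(z)\cap\theta_*\cap D=\varnothing$ whenever $D$ is an $r$-cell on some $J_l$.
\end{enumerate}
\end{lem}
\begin{proof}
A \emph{stretching} is a sequence, indexed by any linear order, with the same Ehrenfeucht--Mostowski type over $B$ as $(b_t)$. A \emph{block} is a convex piece of order type $\Qb$, which we enumerate by $\Qb$. Say that $z$ is \emph{alive} on a block if $C(z)\cap\theta\cap D\neq\varnothing$ for all $\theta\in\Theta$ and all cells $D$ on it. Say that $z$ is \emph{$(\theta,r)$-dead} on a block if $C(z)\cap\theta$ misses every $r$-cell on it.

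We choose pairs $(\theta_\eta,r_\eta)$ for $\eta<\omega_1$ so that the following holds for each $\xi\leq\omega_1$.
\begin{itemize}
\item[$(*_\xi)$] There is a stretching made up of blocks $J_0,I_0,\dots,J_\eta,I_\eta,\dots$ ($\eta<\xi$), followed by blocks $I$ and $J$, and there is a $z$ such that $z$ is alive on $I$ and on each $I_\eta$, $z$ is $(\theta_\eta,r_\eta)$-dead on each $J_\eta$, and $C(z)$ misses every cell on $J$.
\end{itemize}
For $\xi=0$, take $z=b_0$, with $I$ and $J$ the negative and positive parts of the sequence. Each $(*_\xi)$ asserts that a partial type is consistent, so limit stages follow from compactness.

Assume $(*_\xi)$. Put $e_0=I$ and cut $J$ into blocks $e_1<e_2<\dots<J'$. Let $B'$ consist of $B$, $J'$, and all $I_\eta$ and $J_\eta$. Then $(e_i)$ is $B'$-indiscernible. Take a cycle $d_0,\dots,d_n$ over $B'$ as in Lemma~\ref{lem:cycle}. Thus $z$ is alive on $d_0=d_n$, the set $C(z)$ misses every cell on $d_1$, and $d_ld_{l+1}\equiv_{B'}e_0e_1$. These conditions are unchanged if all the blocks are restricted to the same subset of $\Qb$. By Ramsey's theorem we may therefore keep them and assume that $((d_0(t),\dots,d_{n-1}(t)):t\in\Qb)$ is indiscernible over $B'z$.

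Since $z$ is alive on $d_n$ but not on $d_1$, there is an $l$ such that $z$ is alive on $d_{l+1}$ but not on $d_l$. By indiscernibility, $z$ is $(\theta_\xi,r_\xi)$-dead on $d_l$ for some $\theta_\xi$ and $r_\xi$. Let $J_\xi=d_l$, cut $d_{l+1}$ into $I_\xi$ and the new $I$, and let $J'$ be the new $J$. This gives $(*_{\xi+1})$.

Some pair $(\theta_*,r)$ occurs infinitely often. Every finite part of (a) and (b) can then be mapped, preserving order, into the stretching from $(*_{\omega_1})$. Indiscernibility and compactness give $z$.
\end{proof}

The pair $(\theta_*,r)$ depends on $\Theta$. We next make it constant through arbitrarily many nested applications of the lemma.

\begin{defn}
A \emph{stencil} is a tuple of rationals $u_0<v_0<\dots<u_m<v_m$. Its \emph{gaps} are the intervals $(u_l,v_l)$, its \emph{bars} are the intervals $(v_l,u_{l+1})$, and its \emph{hull} is $[u_0,v_m]$. A finite sequence of stencils and cells is \emph{nested} if the hull of each term is contained in a gap of the preceding term.
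\end{defn}

\begin{prop}\label{prop:nested}
There are an $r\geq1$, a definable set $\theta$, an $R$-chain $(b_t:t\in\Qb)$, and a tuple $z_s$ for each stencil $s$, such that the sets $Y_s=\theta\cap C(z_s)$ satisfy the following:
\begin{enumerate}
\item $Y_s$ misses every $r$-cell on a bar of $s$.
\item Every nested sequence of stencils and cells is consistent, where a stencil $s$ stands for $Y_s$.
\end{enumerate}
The family of all $b_t$ and $z_s$ can be taken to be indiscernible over the parameters of $\theta$.
\end{prop}
\begin{proof}
By recursion on $\alpha<\omega_1$ we define a number $r_\alpha$, a sequence $\tau_\alpha$, and a notion of \emph{item of index $\alpha$}. Each item is a triple $p=(\sigma^-,s,\sigma^+)$, where $s$ is a stencil and $\sigma^-<s<\sigma^+$ are increasing tuples of rationals. The gaps, bars, and hull of $p$ are those of $s$, but its coordinates include the entries of $\sigma^-$ and $\sigma^+$.

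A sequence of items and cells is \emph{admissible} if it is nested and the indices of its items strictly increase. It \emph{surrounds} an interval if it is empty or the interval lies in a gap of its last term. In that case none of its coordinates lie in the interval.

The sequence $\tau_\alpha$ will be admissible, will surround $[-1,1]$, and will use only indices below $\alpha$. In an item $p$ of index $\alpha$, the lengths of $\sigma^-$ and $\sigma^+$ are the numbers of negative and of positive coordinates of $\tau_\alpha$. Let $\tau(p)$ be the order-isomorphic copy of $\tau_\alpha$ on the coordinates $\sigma^-\sigma^+$.

A \emph{realization below $\alpha$} consists of an $R$-chain $(b_t:t\in\Qb)$ and a tuple $z_p$ for each item $p$ of index below $\alpha$. With $p$ standing for $C(z_p)$, we require:
\begin{itemize}
\item[(K)] If $p$ has index $\beta$, then $C(z_p)\cap\bigcap\tau(p)$ misses every $r_\beta$-cell on a bar of $p$.
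\item[(L)] Every admissible sequence is consistent.
\end{itemize}
We maintain that realizations exist. For $\alpha=0$ any $R$-chain works, since nested cells contain $b_u$ for every $u$ in the last gap. Limit stages follow from compactness.

Suppose that there is a realization below $\alpha$. The requirements are invariant under $\Aut(\Qb,<)$, so we may take it to be indiscernible. Let $B$ be the set of its parameters whose coordinates avoid $[-1,1]$. Let $\Theta$ be the set of intersections of admissible sequences that surround $[-1,1]$. The sequence $(b_t:-1<t<1)$ is $B$-indiscernible, and by (L) each of its cells meets each member of $\Theta$. Apply Lemma~\ref{lem:alternate}. Let $r_\alpha$ be the resulting number, and let $\tau_\alpha$ be a sequence defining $\theta_*$.

Let $p=(\sigma^-,s,\sigma^+)$ be an item of index $\alpha$. Some automorphism of $\Qb$ carries $\tau(p)$ to $\tau_\alpha$ and the hull of $s$ to $[-1,1]$. By indiscernibility and Lemma~\ref{lem:alternate}, there is a $z_p$ that satisfies (K) and for which
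\[
C(z_p)\cap D\cap\bigcap\pi\neq\varnothing
\]
whenever $D$ is a cell on a gap of $p$ and $\pi$ is an admissible sequence, with indices below $\alpha$, that surrounds the hull of $p$. An admissible sequence containing $p$ consists of such a $\pi$, then $p$, then possibly some nested cells on a gap of $p$. The intersection of those cells is again a cell on that gap. So (L) holds, and we have a realization below $\alpha+1$.

By Fodor's lemma, the indices used in $\tau_\alpha$ have a common countable bound for stationarily many $\alpha$. Only countably many pairs $(\tau_\alpha,r_\alpha)$ respect this bound. Hence there are $\alpha_0<\alpha_1<\dots$ with the same pair $(\tau,r)$. Take a realization below $\sup_l\alpha_l$. Let $\theta=\bigcap\tau$, and let $\sigma^-,\sigma^+$ be the negative and positive coordinates of $\tau$.

Given finitely many stencils in $(-1,1)$, list them as $s_0,s_1,\dots$ so that the lengths of their hulls do not increase. Let $z_{s_l}$ be the parameter of the item $(\sigma^-,s_l,\sigma^+)$ of index $\alpha_l$. Then (1) follows from (K). A nested sequence of these stencils and of cells on $(-1,1)$ is admissible, and remains so when $\tau$ is put in front of it. So (2) follows from (L). Since $(-1,1)\cong\Qb$, compactness and Ramsey's theorem finish the proof.
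\end{proof}

\begin{thm}\label{thm:dichotomy}
If $T$ has SOP$_3$ and is NSOP$_n$ for some $n$, then $T$ has an interval pattern.
\end{thm}
\begin{proof}
Suppose not, and take an indiscernible family as in Proposition~\ref{prop:nested}.

\medskip
\noindent\emph{Claim.} Suppose that finitely many stencils and cells have pairwise disjoint coordinates, and that some rational lies in a gap of each of them. Then they are consistent.

\smallskip
By indiscernibility we may assume that the rational is $0$ and that all the coordinates have distinct absolute values. We fold the line at $0$. Consider any stencil or cell that has $0$ in a gap and whose coordinates have distinct absolute values. It is determined by the increasing tuple of the numbers $-|u|$, for $u$ a coordinate, together with a label recording the signs of the coordinates and whether it is a stencil or a cell.

This presents all such sets as uniform families indexed by labels and tuples of negative rationals. They form a homogeneous family, since an automorphism of the negative rationals extends to an odd automorphism of $\Qb$. In a separated configuration, each member lies closer to $0$ than all coordinates of the preceding member. It is therefore a nested sequence, and is consistent. The claim now follows from Proposition~\ref{prop:interleave}.

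\medskip
Fix $N$. For $1\leq i<j\leq N$, choose an $r$-cell $D_{i,j}$ with its first $r$ coordinates in $(i-\frac14,i)$ and the others in $(j,j+\frac14)$. For each $S\subseteq\{1,\dots,N\}$, choose a stencil $s(S)$ such that
\begin{itemize}
\item every element of $S$ lies in a gap, and
\item for each maximal run $i,\dots,j$ of $\{1,\dots,N\}\setminus S$, the interval $[i-\frac14,j+\frac14]$ lies in a bar.
\end{itemize}
All of these can be chosen with pairwise disjoint coordinates. By the claim, for each $k\in\{1,\dots,N\}$ there is a point
\[
a_k\in\bigcap_{S\ni k}Y_{s(S)}\cap\bigcap_{i<k<j}D_{i,j}.
\]
In particular $a_k\in\theta$. Now define sets in the variable $z$ by
\[
P_k=\{z:R(a_k,z)\},\qquad H_{i,j}=\{z:\theta\cap C(z)\cap D_{i,j}=\varnothing\}.
\]
Their defining formulas do not depend on $N$. If $i<k<j$ and $z\in P_k$, then $a_k$ witnesses that $z\notin H_{i,j}$. On the other hand, $z_{s(S)}$ belongs to $P_k$ for every $k\in S$, and by Proposition~\ref{prop:nested}(1) it belongs to $H_{i,j}$ whenever $[i,j]\cap S=\varnothing$. By compactness $T$ has an interval pattern, a contradiction.
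\end{proof}

\section{Kim's lemma and local character}\label{sec:kim}

A formula $\varphi(x,d)$ \emph{Kim-divides} over a model $N$ if it divides along some global $N$-invariant extension of $\tp(d/N)$. The following notion is due to Hanson \cite{NCTP,Weaves}.

\begin{defn}
$T$ has \emph{generic stationary local character} if for each $\lambda$ there is a $\kappa\geq\lambda$ with the following property. Let $O$ be a $\kappa^+$-saturated model, let $p\in S(O)$, and let $M\preceq O$ have size at most $\lambda$. Then stationarily many $N\in[O]^\kappa$ satisfy $M\preceq N\preceq O$ and:
\begin{itemize}
\item[$(\Xi)$] If $\varphi(x,y)$ is an $M$-formula, $\varphi(x,d)\in p$, and $\tp(d/N)$ has a global $M$-invariant extension, then $\varphi(x,d)$ does not Kim-divide over $N$.
\end{itemize}
\end{defn}

The two types in the next proof are adapted from Hanson's argument for grids \cite[Sec.~5]{Weaves}, and the use of saturation to obtain heirs is \cite[Fact~0.4]{NCTP}.

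\begin{prop}\label{prop:failure}
Let $T$ be any theory with an interval pattern.
\begin{enumerate}
\item There are a model $N$, a formula $\varphi$, an $N$-coheir $p$, and a strong $N$-heir-coheir $q$ with $p\res N=q\res N$, such that $\varphi$ $2$-divides along $p$ and does not divide along $q$.
\item $T$ does not have generic stationary local character.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\varphi$ and $b_{i,j}$ from Lemma~\ref{lem:one-formula}, and let $B=\{b_{i,j}:i<j<\omega\}$. Fix a non-principal ultrafilter $\mathcal U$ on $\omega$ and put
\[
q_i=\lim_{j\to\mathcal U}\tp(b_{i,j}/\Mb),\qquad q=\lim_{i\to\mathcal U}q_i.
\]
The type over $B$ of a finite Morley sequence in $q$ is a limit of types of tuples indexed by pairwise disjoint intervals. So $\varphi$ does not divide along $q$.

Call a model $N\supseteq B$ \emph{rich} if for every $i<\omega$ and every finite $F\subseteq N$, some $c_{i,F}\in N$ realizes $q_i\res BF$. Given such an $N$, let $\mathcal V$ be an ultrafilter on its finite subsets that contains $\{F:e\in F\}$ for each $e\in N$. Put
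\[
p=\lim_{F\to\mathcal V}\ \lim_{i\to\mathcal U}\tp(c_{i,F}/\Mb).
\]
Then $p$ is an $N$-coheir and $p\res N=q\res N$. If $i<i'<j'$, then $\varphi(x,c_{i,F})$ is inconsistent with $\varphi(x,b_{i',j'})$, because $c_{i,F}\models q_i\res B$. Hence, for $d\models q\res N$, the formula $\varphi(x,d)$ is inconsistent with every $\varphi(x,c_{i,F})$. It is then also inconsistent with $\varphi(x,d')$ for $d'\models p\res Nd$. Thus $\varphi$ $2$-divides along $p$.

For (1), let $N\supseteq B$ be $\aleph_1$-saturated, and so rich. Each $q^{\otimes m}$ is finitely satisfiable in $B$. Suppose that $\chi(\bar y,e,c)\in q^{\otimes m}$ with $e\in N$. Choose $c'\in N$ with $c'\equiv_{Be}c$. By $B$-invariance, $\chi(\bar y,e,c')\in q^{\otimes m}$. So $q$ is a strong $N$-heir-coheir.

For (2), let $M\supseteq B$ be a model of size $\lambda=|T|$, and let $\kappa\geq\lambda$ be arbitrary. Build an increasing elementary chain $(O_\alpha:\alpha<\kappa^+)$ of $\kappa^+$-saturated models containing $M$, with $d_\alpha\in O_{\alpha+1}$ realizing $q\res O_\alpha$. Its union $O$ is $\kappa^+$-saturated. The $d_\alpha$ form a Morley sequence in $q$, so some type over $O$ contains every $\varphi(x,d_\alpha)$.

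The rich models $N$ of size $\kappa$ with $M\preceq N\preceq O$ form a club in $[O]^\kappa$. Each is contained in some $O_\alpha$. Then $\tp(d_\alpha/N)$ extends to the $M$-invariant type $q$, and $\varphi(x,d_\alpha)$ Kim-divides over $N$. So $(\Xi)$ fails on a club.
\end{proof}

With Proposition~\ref{prop:grids}, this removes $\mathsf{GCH}$ from Hanson's theorem on grids.

\begin{thm}\label{thm:main}
Suppose that $T$ is NSOP$_n$ for some $n$. The following are equivalent.
\begin{enumerate}
\item $T$ is NSOP$_1$.
\item $T$ is NATP.
\item $T$ satisfies $(\star)$.
\item Whenever $M$ is a model and $\varphi(x,b)$ $2$-divides along an $M$-coheir extending $\tp(b/M)$, it divides along every strong $M$-heir-coheir extending $\tp(b/M)$.
\item $T$ has generic stationary local character.
\item $T$ has no interval pattern.
\end{enumerate}
\end{thm}
\begin{proof}
ATP implies SOP$_1$ \cite{AK}, so (1) implies (2). By \cite[Prop.~1.7]{NCTP}, (2) implies (3), and by \cite[Prop.~3.10]{NCTP}, (3) implies (5). Condition (4) is a special case of (3). Each of (4) and (5) implies (6) by Proposition~\ref{prop:failure}. Finally, (6) implies NSOP$_3$ by Theorem~\ref{thm:dichotomy}, and NSOP$_3$ theories are NSOP$_1$ by \cite{Che26,Mut}.
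\end{proof}

The classes NBTP and NCTP lie between (1) and (2) \cite{NKL,NCTP}, so they may be added to the list. Moreover, ATP implies TP$_2$ \cite{AK}, and a theory that is both NSOP$_1$ and NTP$_2$ is simple \cite[Thm.~III.7.11]{Sh}. So the collapse within NTP$_2$ asked about in \cite{Che14} is a special case.

\section{Grids in NSOP$_4$ theories}\label{sec:grids}

Throughout this section, $T$ is NSOP$_4$ and $\varphi(x,y)$ has an infinite $2$-grid. We call the first coordinate of the grid the \emph{level} and the second the \emph{time}. We will add families of sets, one family at a time, whose members exclude prescribed sets of levels.

\begin{defn}
For $\alpha<\omega_1$, an \emph{$\alpha$-frame} consists of pairwise disjoint linear orders $L$ (the levels) and $V_\beta$ for $\beta<\alpha$ (the rows), with a relation $E\subseteq(\bigcup_\beta V_\beta)\times L$. Let $\Ab_\alpha$ be the Fra\"iss\'e limit of the finite $\alpha$-frames.
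\end{defn}

\begin{fact}[{\cite{AH,NR}}]\label{fact:ramsey}
Let $A$ and $B$ be finite linearly ordered structures in a finite relational language. There is a finite linearly ordered structure $C$ such that every $2$-coloring of the copies of $A$ in $C$ is constant on the copies inside some copy of $B$.
\end{fact}

This applies to finite frames once their sorts are ordered consecutively. By compactness it has the usual consequence. Consider a satisfiable set of requirements, with parameters $z$, on a family of possibly infinite tuples indexed by $\Ab_\alpha$. If the requirements are invariant under $\Aut(\Ab_\alpha)$, then they are satisfied by a family that is \emph{frame-indiscernible over $z$}, meaning that automorphisms of $\Ab_\alpha$ induce elementary maps fixing $z$.

\begin{defn}
Fix an $\alpha$-frame and a linear order of times. A \emph{selection} consists of finitely many elements $v$, at most one from each row, and finitely many pairs $(\rho,t)$ of a level and a time. The pairs must be strictly increasing in both coordinates, and no chosen $v$ may be $E$-related to a chosen $\rho$.

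Suppose that formulas $\psi_\beta(x,w_\beta)$ and finite sets $F_\beta\subseteq\beta$ are given for $\beta<\alpha$. An \emph{$\alpha$-system} consists of sets $G_{\rho,t}=\varphi(\Mb,g_{\rho,t})$, and sets $W_v=\psi_\beta(\Mb,w_v)$ for $v\in V_\beta$, satisfying the conditions below. We identify a selection with the intersection of the corresponding sets.
\begin{itemize}
\item[(S1)] $G_{\rho,t}\cap G_{\rho',t'}=\varnothing$ whenever $\rho>\rho'$ and $t<t'$.
\item[(S2)] Every selection is non-empty.
\item[(S3)] If $v\in V_\beta$ and $v\mathrel{E}\rho$, then $W_v$ misses every selection whose set of rows is $F_\beta$ and which has exactly one pair, of level $\rho$.
\end{itemize}
We say that \emph{$\alpha$-systems exist} if there is one for every finite frame and finite order of times. By compactness there is then one for every frame and every order.
\end{defn}

The $2$-grid shows that $0$-systems exist. If $\alpha$-systems exist, then there is an \emph{indiscernible} one on $\Ab_\alpha$ and $\Qb$. By this we mean that it is frame-indiscernible and that the sequence $((g_{\rho,t})_{\rho}:t\in\Qb)$ is indiscernible over the $w_v$. To get one, apply Fact~\ref{fact:ramsey} and then Ramsey's theorem.

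\begin{lem}\label{lem:four}
Fix an indiscernible $\alpha$-system. There are a finite $F\subseteq\alpha$ and a formula $\psi=\bigwedge_{i<h}\varphi(x,y_i)$ such that, for any disjoint finite sets of times $\Lambda^+$ and $\Lambda^-$, some instance $W$ of $\psi$ satisfies the following:
\begin{enumerate}
\item[(a)] $W$ meets every selection whose times lie in $\Lambda^+$.
\item[(b)] $W$ misses every selection whose set of rows is $F$ and which has exactly one pair, with time in $\Lambda^-$.
\end{enumerate}
\end{lem}
\begin{proof}
A \emph{stretching} is a system on $\Ab_\alpha$, with any order of times, whose finite parts have the same types as the corresponding parts of the given system. A \emph{block} is a convex set of times of order type $\Qb$. Say that $z$ is \emph{alive} on a set of times if $\varphi(\Mb,z)$ meets every selection with times in that set. Say that $z$ \emph{excludes} a time $t$ if $\varphi(\Mb,z)$ misses $G_{\rho,t}$ for every $\rho$. Let $Y_m=\{j_1<i_1<\dots<j_m<i_m\}$, and consider this statement:
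\begin{itemize}
\item[$(P_m)$] There are a stretching with times $I+J+Y_m$, where $I$ and $J$ are blocks, and a $z$ that is alive on $I\cup\{i_1,\dots,i_m\}$ and excludes every time in $J\cup\{j_1,\dots,j_m\}$.
\end{itemize}
To see $(P_0)$, let $I$ and $J$ be the negative and positive times. Given a finite subframe, choose a level $\rho$ above its levels and related to none of its elements. By (S1) and (S2), $z=g_{\rho,0}$ works on that subframe. Now apply compactness.

If $(P_m)$ holds for all $m$, then by indiscernibility in time the lemma holds with $\psi=\varphi$ and $F=\varnothing$. So fix $m$ such that $(P_m)$ holds and $(P_{m+1})$ fails.

Let $I_0$ be a copy of $\Qb$. Let $X_\xi$ be the order $u_0<t_0<\dots<u_\eta<t_\eta<\cdots$ ($\eta<\xi$), and put
\[
\Lambda_\xi=I_0\cup\{t_\eta:\eta<\xi\}\cup\{i_1,\dots,i_m\}.
\]
We choose finite sets $F^\eta\subseteq\alpha$ and $T^\eta\subseteq\Lambda_\eta$ for $\eta<\omega_1$ so that the following holds for each $\xi\leq\omega_1$.
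\begin{itemize}
\item[$(*_\xi)$] There are a stretching with times $I_0+X_\xi+I+J+Y_m$, where $I$ and $J$ are blocks, and a $z$ such that
\begin{itemize}
\item $z$ is alive on $\Lambda_\xi\cup I$,
\item $z$ excludes every time in $J\cup\{j_1,\dots,j_m\}$, and
\item for $\eta<\xi$, the set $\varphi(\Mb,z)$ misses every selection whose set of rows is $F^\eta$ and whose set of times is $T^\eta\cup\{u_\eta\}$.
\end{itemize}
\end{itemize}
We get $(*_0)$ from $(P_m)$ by cutting $I$ in two. Limit stages follow from compactness.

Assume $(*_\xi)$. Cut $J$ into blocks $J_0<J'$. Let $B$ consist of the $w_v$ and the $g_{\rho,t}$ with $t\notin I\cup J_0$. Keeping $B$ fixed, pass to a stretching in which $I+J_0$ is replaced by blocks $K_0<K_1<\cdots$. By indiscernibility in time and compactness, for each $k$ there is a $z_k$ satisfying the three conditions of $(*_\xi)$ with $\bigcup_{l<k}K_l$ in place of $I$ and $\bigcup_{l>k}K_l\cup J'$ in place of $J$. Identify each block with its tuple of parameters. By Ramsey's theorem we may assume that $((K_k,z_k):k<\omega)$ is $B$-indiscernible.

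Apply Lemma~\ref{lem:cycle} with $n=4$. Let $d_0,d_1,d_2,d_3$ be the blocks of the cycle, and let $z$ now be the tuple paired with $d_0$. Then:
\begin{itemize}
\item putting either $d_1+d_2$ or $d_2+d_3$ in place of $I+J_0$ gives a stretching;
\item $z$ satisfies those requirements of $(*_\xi)$ that involve only $B$;
\item $z$ excludes every time in $d_1$ and is alive on $\Lambda_\xi\cup d_3$.
\end{itemize}
These conditions are invariant under $\Aut(\Ab_\alpha)$. By Fact~\ref{fact:ramsey} we may assume that the family formed by $B,d_1,d_2,d_3$ is frame-indiscernible over $z$. A selection contains no $E$-edges, so whether $\varphi(\Mb,z)$ meets it now depends only on its rows and its times.

Fix a time $u\in d_2$. Suppose that $z$ were alive on $\Lambda_\xi\cup\{u\}$. Choose $j\in d_1$, and let $J''$ be the part of $d_1$ before $j$. Then the times $I_0+J''+\{j<u\}+Y_m$ would witness $(P_{m+1})$, contrary to the choice of $m$.

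Therefore $\varphi(\Mb,z)$ misses a selection with times in $\Lambda_\xi\cup\{u\}$. It involves $u$, because $z$ is alive on $\Lambda_\xi$. Let $F^\xi$ be its set of rows and $T^\xi$ its set of other times. Put $u_\xi=u$, choose $t_\xi\in d_3$, let the new $I$ be the part of $d_3$ after $t_\xi$, and let the new $J$ be $J'$. This gives $(*_{\xi+1})$.

By Fodor's lemma there are $\eta_0<\eta_1<\dots$ for which $(F^{\eta_l},T^{\eta_l})$ has a constant value $(F,T_*)$. Each time in $T_*$ lies before all the times $u_{\eta_l},t_{\eta_l}$ or after all of them. Take the stretching and the tuple $z$ from $(*_{\omega_1})$, and fix a finite subframe. Choose levels $\rho(t)$ for $t\in T_*$, increasing with $t$ and related to no element of the subframe. Place them below the levels of the subframe for the early times and above them for the late times. Let
\[
W=\varphi(\Mb,z)\cap\bigcap_{t\in T_*}G_{\rho(t),t}.
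\]
A selection from the subframe, with times among the $u_{\eta_l}$ and $t_{\eta_l}$, remains a selection when the pairs $(\rho(t),t)$ are added. So on this subframe $W$ satisfies (a) for the times $t_{\eta_l}$ and (b) for the times $u_{\eta_l}$. These times alternate, so $\Lambda^+\cup\Lambda^-$ has an order embedding sending $\Lambda^+$ into the former and $\Lambda^-$ into the latter. Indiscernibility in time and compactness give the lemma with $h=|T_*|+1$.
\end{proof}

\begin{thm}\label{thm:grid}
For an NSOP$_4$ theory $T$, the following are equivalent.
\begin{enumerate}
\item $T$ has an infinite $k$-grid for some $k$.
\item $T$ has an infinite $2$-grid.
\item $T$ has PM$^{(2)}$.
\end{enumerate}
\end{thm}
\begin{proof}
Proposition~\ref{prop:grids} shows that (1) implies (2), and (3) implies (1) by compactness. Assume (2). We choose $\psi_\alpha$ and $F_\alpha$ by recursion so that $\alpha$-systems exist for every $\alpha<\omega_1$. A finite frame has only finitely many non-empty rows, so there is nothing to do at limit stages.

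Given an indiscernible $\alpha$-system, let $\psi_\alpha$ and $F_\alpha$ come from Lemma~\ref{lem:four}. Consider a finite $(\alpha+1)$-frame with levels $L$, and a finite order of times $\Lambda$. Embed the frame, without the row $V_\alpha$, into $\Ab_\alpha$. Embed $\Lambda\times L$ into $\Qb$, and put
\[
G'_{\rho,t}=G_{\rho,(t,\rho)}.
\]
Keep the old sets $W_v$. For $v\in V_\alpha$, let $W_v$ be the set given by Lemma~\ref{lem:four} for
\[
\Lambda^-=\Lambda\times\{\rho\in L:v\mathrel{E}\rho\},\qquad \Lambda^+=(\Lambda\times L)\setminus\Lambda^-.
\]
Since $t<t'$ implies $(t,\rho)<(t',\rho')$, condition (S1) is inherited, as are (S2) and (S3) for the old rows. The new instances of (S2) and (S3) follow from (a) and (b) of the lemma. So $(\alpha+1)$-systems exist.

There are only countably many possible formulas $\psi_\alpha$. By Fodor's lemma there are $\alpha_0<\alpha_1<\dots$ with the same $\psi$ and the same $F\subseteq\alpha_0$. Given a graph on $\{0,\dots,N-1\}$, form a frame with
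\begin{itemize}
\item levels $\rho_0<\dots<\rho_{N-1}$,
\item elements $v_i\in V_{\alpha_i}$, where $v_i\mathrel{E}\rho_j$ if and only if $i$ and $j$ are adjacent, and
\item for each $\beta\in F$, an element $e_\beta\in V_\beta$ related to no level.
\end{itemize}
In a system on this frame with times $0,\dots,N-1$, put
\[
X_i=W_{v_i}\cap G_{\rho_i,i}\cap\bigcap_{\beta\in F}W_{e_\beta}.
\]
These are instances of a formula that does not depend on the graph. If $i$ and $j$ are adjacent, then $X_i\cap X_j=\varnothing$ by (S3). If $A$ contains no edge, then $\bigcap_{i\in A}X_i$ is a selection, and it is non-empty by (S2). Thus $T$ has PM$^{(2)}$.
\end{proof}

By Theorems~\ref{thm:main} and~\ref{thm:grid}, Bailetti's question for NSOP$_4$ theories is equivalent to the following.

\begin{quest}\label{quest:gap}
Does every NSOP$_4$ theory with an interval pattern have an infinite grid?
\end{quest}

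Lemma~\ref{lem:four} uses the fact that a $4$-cycle has only one block, $d_2$, on which the behavior of $z$ is unknown. Longer cycles have several, and the argument does not apply to them.

\begin{quest}
Does Theorem~\ref{thm:grid} hold for NSOP$_n$ theories when $n\geq5$?
\end{quest}

\begin{thebibliography}{99}

\bibitem{AH} F.~G. Abramson and L.~A. Harrington. Models without indiscernibles. \emph{Journal of Symbolic Logic}, 43(3):572--600, 1978.

\bibitem{AK} J.~Ahn and J.~Kim. SOP$_1$, SOP$_2$, and antichain tree property. \emph{Annals of Pure and Applied Logic}, 175(3):103402, 2024.

\bibitem{AKL} J.~Ahn, J.~Kim, and J.~Lee. On the antichain tree property. \emph{Journal of Mathematical Logic}, 23(2), 2022.

\bibitem{Bai24} M.~Bailetti. A walk on the wild side: Notions of maximality in first-order theories. arXiv:2409.19236, 2024.

\bibitem{Bai26} M.~Bailetti. Toward a new dichotomy in NSOP theories. arXiv:2611.36324, 2026.

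\bibitem{Che14} A.~Chernikov. Theories without the tree property of the second kind. \emph{Annals of Pure and Applied Logic}, 165(2):695--723, 2014.

\bibitem{Che26} A.~Chernikov. SOP$_2$=SOP$_3$. arXiv:2608.13291, 2026.

\bibitem{NCTP} J.~E. Hanson. Bi-invariant types, reliably invariant types, and the comb tree property. arXiv:2306.08239, 2023.

\bibitem{Weaves} J.~E. Hanson. A combinatorial characterization of Kim's lemma for pairs of bi-invariant types. arXiv:2507.21366, 2025.

\bibitem{KRS} I.~Kaplan, N.~Ramsey, and P.~Simon. Generic stability independence and treeless theories. \emph{Forum of Mathematics, Sigma}, 12, 2024.

\bibitem{NKL} A.~Kruckman and N.~Ramsey. A New Kim's Lemma. \emph{Model Theory}, 3(3):825--860, 2024.

\bibitem{Mut} S.~Mutchnik. On NSOP$_2$ theories. \emph{Journal of the European Mathematical Society}, 28:3475--3498, 2026.

\bibitem{Mut26} S.~Mutchnik. Some applications of the real strict order property hierarchy. arXiv:2606.28740, 2026.

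\bibitem{NR} J.~Ne\v{s}et\v{r}il and V.~R\"odl. Partitions of finite relational and set systems. \emph{Journal of Combinatorial Theory, Series A}, 22(3):289--312, 1977.

\bibitem{Sh} S.~Shelah. \emph{Classification Theory and the Number of Non-Isomorphic Models}. North-Holland, second edition, 1990.

\bibitem{Sh500} S.~Shelah. Toward classifying unstable theories. \emph{Annals of Pure and Applied Logic}, 80(3):229--255, 1996.

\end{thebibliography}

\end{document}
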